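\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title[Reconstruction from finite group scheme torsors]{Reconstruction of fields and affine varieties from finite group scheme torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification} Primary 14F35, 14L15 Secondary 12F15, 14F22.}
\thanks{\textit{Key words and phrases}. Finite group scheme, Nori fundamental group scheme, Anabelian geometry.}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\newcommand{\ka}{{\bf k}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\ga}{\mathbb{G}_{\rm a}}
\newcommand{\pn}{\pi^{\mathrm N}}
\newcommand{\ra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
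\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We show that a normal affine variety of dimension at least two over a perfect field of positive characteristic can be recovered from its torsors under infinitesimal group schemes, and that the same holds for function fields. More precisely, every isomorphism between the local Nori fundamental group schemes comes from a unique isomorphism of the varieties, or of the fields. This proves the Neukirch--Uchida type conjecture of Romagny, Tonini and Zhang in every transcendence degree greater than one. Over an algebraically closed field, we deduce that all these varieties are anabelian with respect to the full Nori fundamental group scheme.
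\end{abstract}
\maketitle

\section{Introduction}
The theorem of Neukirch and Uchida says that a global field is determined by its absolute Galois group (see \cite{Uch} for function fields). The subject of this paper is the corresponding problem in which finite groups are replaced with finite group schemes, and above all with infinitesimal ones.

Let $\ka$ be a perfect field of characteristic $p>0$. Romagny, Tonini and Zhang \cite{RTZ} attach to each reduced $\ka$-algebra $A$ its \emph{local Nori fundamental group scheme}, which we denote by $\pi(A)$. It is a projective limit of infinitesimal (that is: finite and connected) group schemes over $\ka$, and it is characterized by the formula
$$\Hom(\pi(A),G)=H^1_{\mathrm{fppf}}(A,G)$$
for infinitesimal $G$. For a field $K$, it is a purely inseparable counterpart of the absolute Galois group. They conjectured the following analogue of the Neukirch--Uchida theorem (\cite[Conjecture I]{RTZ}): a finitely generated transcendental field extension $K$ of $\ka$ is determined, up to isomorphism, by $\pi(K)$. To our knowledge, this was not known in any transcendence degree. The work on $\pi(A)$ in \cite{Ot} and \cite{OTZ} concerns a different problem, namely the description of its finite quotients in the case of curves.

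Suppose that $A$ and $A'$ are normal domains essentially of finite type over $\ka$ (for example, finitely generated fields), and that $A$ has transcendence degree at least two over $\ka$. We prove the following.
\begin{enumerate}
\item If $\pi(A)\cong \pi(A')$, then $A\cong A'$ over $\ka$ (Theorem \ref{weak}).

\item Every isomorphism $\pi(A')\to\pi(A)$ is induced by a unique $\ka$-algebra isomorphism $A\to A'$ (Theorem \ref{main}).

\item If $\ka$ is algebraically closed, then the isomorphisms $A\to A'$ correspond bijectively to the conjugacy classes of isomorphisms between the full Nori fundamental group schemes (Theorem \ref{full}).
\end{enumerate}
Thus the conjecture holds in each transcendence degree greater than one, in a stronger form and for a larger class of rings. We do not decide it in transcendence degree one (see Remark \ref{curves}).

It is instructive to compare these statements with the ones known for Galois groups. By the work of Bogomolov--Tschinkel \cite{BT} and Pop \cite{Pop12}, a function field of transcendence degree at least two over $\overline{\Ff}_p$ is determined by its absolute Galois group, necessarily only up to purely inseparable extensions. Cadoret and Pirutka \cite{CP} recover function fields from Milnor $K$-theory. As for affine varieties, Achinger \cite{Ach} showed that the \'etale fundamental group distinguishes affine spaces of different dimensions in characteristic $p$. Here the base field is any perfect field, there is no inseparable ambiguity, and no hyperbolicity is assumed: the affine spaces are covered as well.

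Our argument has a parallel in the work of Hoffmann and Kowalski \cite[Sections 4 and 5]{HK}. They encode a $p$-basis of a field $K$ by an action of the Frobenius kernel of $\ga^e$ whose field of constants is $K^p$, and they recover a field with a finite group scheme action from the constants, over which the field is finite. Here only the torsors are given and the field is unknown. Torsors under the Frobenius kernel of $\ga$ turn out to encode $p$-dependence, and $p$-dependence gives back the constants. The rest is mostly finite-dimensional linear algebra over the constants.

Several ingredients have known sources. Reading dependence from symbols is the strategy of the Bogomolov program (\cite{BT, Pop12, CP}). Recovering a field as a ring of direction-preserving endomorphisms is classical (\cite[Chapter II]{Art}). The estimate in Lemma \ref{growth} is of the kind used for wound unipotent groups (\cite{Oe}).

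The plan of the paper is the following. Section \ref{secsetup} contains the definitions and shows that an isomorphism of fundamental group schemes respects certain cup products. In Section \ref{secforms}, we show that these cup products retain a lot of information about differential forms. In Section \ref{secconst}, we recover the ring of constants and prove the first two results above. In Section \ref{secfull}, we pass to arbitrary finite group schemes using the connected-\'etale decomposition.

\section{Infinitesimal torsors: set-up and symbols}\label{secsetup}
This section fixes the notation and collects the facts about torsors which are needed later. Throughout, $\ka$ is a perfect field of characteristic $p>0$, all rings are commutative, and cohomology is taken in the fppf topology. The Cartier dual of a finite locally free commutative group scheme $N$ is denoted by $N^\vee$, and $\Omega_R$ is the module of absolute K\"ahler differentials of a ring $R$.

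\subsection{Infinitesimal torsors: definitions and examples}
\begin{definition}
A $\ka$-algebra $A$ is \emph{admissible} if it is a normal domain and a localization of a finitely generated $\ka$-algebra. We write $e(A)$ for the transcendence degree over $\ka$ of its field of fractions $K$.
\end{definition}
Since $\ka$ is perfect, $e(A)=\dim_K\Omega_K$ is the imperfection degree of $K$, and $A$ is a finite $A^p$-module. Normality gives $A\cap K^p=A^p$, so the differential $d$ embeds $A/A^p$ in $\Omega_K$.

\begin{remark}\label{yoneda}
Let $A$ and $A'$ be reduced $\ka$-algebras.
\begin{enumerate}
\item A torsor over $A$ under an infinitesimal group scheme has no non-trivial automorphisms, because its automorphism scheme is a nilpotent thickening of the unit section.

\item The functor $G\mapsto H^1(A,G)$ on infinitesimal group schemes over $\ka$ is pro-represented by $\pi(A)$ (\cite[Proposition 2.13]{RTZ}, see also \cite[Section 2.1]{OTZ}). In particular, it preserves finite products and takes closed embeddings to injections.

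\item Hence an isomorphism $\pi(A')\to \pi(A)$ is the same as a family of bijections
$$\Phi:H^1(A,G)\ra H^1(A',G),$$
which is natural in the infinitesimal group scheme $G$. We call such a family a \emph{torsor isomorphism} from $A$ to $A'$.
\end{enumerate}
\end{remark}

For a finite projective module $M$ over an $\Ff_p$-algebra $R$, we denote by $M^{(p^n)}$ its $n$-th Frobenius twist, and by $M[n]$ the kernel of the Frobenius morphism of vector groups $M\to M^{(p^n)}$. In particular, the free module of rank one gives $\alpha_{p^n}$.

\begin{example}\label{ex}
We will use two kinds of torsors.
\begin{enumerate}
\item For $q=p^n$, we have $H^1(R,\alpha_q)=R/R^q$, where $x\in R$ corresponds to the torsor $z^q=x$. The endomorphism $a\in R$ of $\alpha_q$ acts on $R/R^q$ as multiplication by $a^q$. The exact sequence
$$0\ra\alpha_p\ra\alpha_{p^2}\ra\alpha_p\ra 0$$
induces the map $R/R^p\to R/R^{p^2}$ given by $x\mapsto x^p$, followed by the projection $R/R^{p^2}\to R/R^p$.

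\item Let $V$ be a finite-dimensional $\ka$-vector space, let $q=p^n$, and let $G$ be the kernel of the Frobenius morphism $\GL(V)\to\GL(V^{(q)})$. A $G$-torsor is a $\GL(V)$-torsor with a trivialization of the induced $\GL(V^{(q)})$-torsor. Thus $G$-torsors over a $\ka$-algebra $R$ correspond to finite projective $R$-modules $M$ equipped with an isomorphism $M^{(q)}\cong V^{(q)}\otimes_\ka R$.
\end{enumerate}
\end{example}

\subsection{Symbols}
Suppose first that $R$ is a localization of a smooth algebra over a perfect field of characteristic $p$. Let $B_R\subseteq Z_R\subseteq\Omega_R$ be the groups of exact and of closed forms. The \emph{Cartier operator} $C:Z_R\to\Omega_R$ is additive and surjective, its kernel is $B_R$, and it satisfies
$$C(a^p\omega)=aC(\omega),\qquad C(y^{p-1}dy)=dy.$$
The group schemes $\alpha_{p^n}$ are killed by $p$, so their Cartier pairings take values in $\mu_p$. The resulting cup products were computed by Artin and Milne (\cite{AM}, see also \cite[Section III.5]{Mi}).

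\begin{fact}\label{am}
For $R$ as above, there are isomorphisms, natural in $R$:
$$H^2(R,\mu_p)\cong\Omega_R/(1-C)Z_R,$$
$$H^1(R,\alpha_p^\vee)\cong B_R,\qquad H^1(R,\alpha_{p^2}^\vee)\cong\{\eta\in Z_R\ |\ C\eta\in B_R\}.$$
If $[\omega]\in H^2(R,\mu_p)$ denotes the class of $\omega\in\Omega_R$, then for $q\in\{p,p^2\}$, $x\in R/R^q$ and $\eta\in H^1(R,\alpha_q^\vee)$, we have
$$x\cup\eta=[x\eta].$$
Under a suitable isomorphism $\alpha_p\cong\alpha_p^\vee$ over $\Ff_p$, the class $y\in R/R^p$ corresponds to $dy\in B_R$.
\end{fact}
We fix such an isomorphism $\alpha_p\cong\alpha_p^\vee$. Then the \emph{symbol} $x\cup y\in H^2(R,\mu_p)$ is defined for every $\Ff_p$-algebra $R$ and all $x,y\in R/R^p$. Admissible rings may be singular, so we record what remains of Fact \ref{am} in general.

\begin{lemma}\label{symbols}
Let $R$ be any $\Ff_p$-algebra and let $S(R)\subseteq H^2(R,\mu_p)$ be the subgroup generated by the symbols.
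\begin{enumerate}
\item There is an additive surjection $[\,\cdot\,]_R:\Omega_R\to S(R)$ such that for all $x,y\in R$:
$$[x\,dy]_R=x\cup y,\qquad [dy]_R=0,\qquad [x^py^{p-1}dy]_R=[x\,dy]_R.$$

\item Let $M$ be a finite projective $R$-module and $n\in\{1,2\}$. Then $x\cup\eta\in S(R)$ for all $x\in H^1(R,M[n])$ and $\eta\in H^1(R,M[n]^\vee)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identities
$$x\cup yz=xy\cup z+xz\cup y,\qquad 1\cup y=0,\qquad x^py^{p-1}\cup y=x\cup y$$
hold over the polynomial ring $\Ff_p[x,y,z]$ by Fact \ref{am}, so they hold over $R$ by pull-back. The group $\Omega_R$ is the quotient of $R\otimes_{\Ff_p}R$ by the relations $x\otimes yz=xy\otimes z+xz\otimes y$. This gives Item (1).

For Item (2), we write $M$ as a direct summand of a free module, which reduces the claim to $M=R$. The group scheme $\alpha_{p^n}^\vee$ is the kernel of the Frobenius morphism on the group $W_n$ of Witt vectors of length $n$, and $H^1(R,W_n)=0$. Hence $\eta$ comes from a point of $W_n(R)$. It follows that $x\cup\eta$ is pulled back from a polynomial ring in $n+1$ variables over $\Ff_p$. Over that ring, every class is a sum of symbols by Fact \ref{am}.
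\end{proof}

\subsection{Torsor isomorphisms and twisted cup products}
If $P$ is a $G$-torsor over $A$ and $G$ acts on a group scheme $N$ by automorphisms, then ${}^PN$ denotes the twist of $N$ by $P$. All representations are finite-dimensional. For a representation $V$ of $G$, the twist $M={}^PV$ is a finite projective $A$-module, and we have
$${}^P(V[n])=M[n],\qquad {}^P(V[n]^\vee)=M[n]^\vee,\qquad {}^P(V^{(p)})=M^{(p)}.$$
Note that $V[n]^\vee$ is infinitesimal, since $V[n]$ is unipotent.

\begin{prop}\label{transfer}
Let $\Phi$ be a torsor isomorphism from $A$ to $A'$. Below, $G$ ranges over infinitesimal group schemes, $P\in H^1(A,G)$ and $P':=\Phi(P)$.
\begin{enumerate}
\item For each commutative infinitesimal group scheme $N$ with an action of $G$, $\Phi$ induces a group isomorphism
$$\Phi_N:H^1(A,{}^PN)\ra H^1(A',{}^{P'}N),$$
which is natural in $N$. If the action is trivial, then $\Phi_N$ is the given map $H^1(A,N)\to H^1(A',N)$.

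\item There is an isomorphism $\beta:S(A)\to S(A')$, independent of $G$ and $P$, such that
$$\beta(x\cup\eta)=\Phi_N(x)\cup\Phi_{N^\vee}(\eta)$$
whenever $N=V[n]$ for a representation $V$ of $G$ and $n\in\{1,2\}$, $x\in H^1(A,{}^PN)$, and $\eta\in H^1(A,{}^PN^\vee)$.
\end{enumerate}
\end{prop}
\begin{proof}
The fibre over $P$ of the map $H^1(A,N\rtimes G)\to H^1(A,G)$ is the quotient of $H^1(A,{}^PN)$ by the automorphism group of $P$, and this group is trivial by Remark \ref{yoneda}(1). So $\Phi$ restricts to a bijection $\Phi_N$, which is natural in $N$. Naturality for the projections and for the addition $N\times N\to N$ shows that $\Phi_N$ is additive. If the action is trivial, we use naturality for the projection $N\times G\to N$. This proves Item (1).

For Item (2), let $N$ be a finite product of group schemes of the form $V[n]$. Consider the Heisenberg group scheme $H=\mu_p\times N\times N^\vee$ with the multiplication
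$$(z,u,\chi)(z',u',\chi')=(zz'\chi'(u),\,u+u',\,\chi+\chi').$$
It is infinitesimal, and $G$ acts on it. The element of $H^1(A,(N\times N^\vee)\rtimes G)$ given by $(P,x,\eta)$ lifts to $H\rtimes G$ if and only if $(x,\eta)$ lifts to $H^1(A,{}^PH)$. The obstruction to the latter is $\pm\, x\cup\eta\in H^2(A,\mu_p)$ (see e.g. \cite{PR}). The existence of a lift is preserved by $\Phi$ and by $\Phi^{-1}$. Decomposing $N$ into its factors, we get
$$\sum_i x_i\cup\eta_i=0\quad\Longleftrightarrow\quad \sum_i\Phi(x_i)\cup\Phi(\eta_i)=0$$
for any finite sum of cup products as in the statement. Applied to symbols only, this shows that $x\cup y\mapsto\Phi(x)\cup\Phi(y)$ defines an isomorphism $\beta:S(A)\to S(A')$. By Lemma \ref{symbols}(2), a general product $x\cup\eta$ equals a sum of symbols. Applying the equivalence to this relation gives the required formula.
\end{proof}

\section{Symbols and differential forms}\label{secforms}
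Here we fix an admissible ring $A$ with $e(A)\geqslant 2$, and $K$ is its field of fractions. We write $\Omega$, $Z$, $B$ and $[\,\cdot\,]$ for $\Omega_K$, $Z_K$, $B_K$ and $[\,\cdot\,]_K$. The operations $C$ and $[\,\cdot\,]$ are applied to tuples coordinate-wise. The forms $dx$ with $x\in A$ span $\Omega$ over $K$, and they span $B$ over $K^p$. The assumption $e(A)\geqslant 2$ is mostly used through the following property:
\begin{equation}\label{wedge}
\text{if $dx,dy$ are linearly independent and $\omega\wedge dx=\omega\wedge dy=0$, then $\omega=0$.}
\end{equation}

We choose $t\in A$ which is transcendental over $\ka$. On a normal projective model of $K$, the function $t$ has a pole along some prime divisor. Let $\mathcal O$ be the local ring of this divisor, and let $|\cdot|$ be a corresponding absolute value on $K$, so that $|t|>1$. The ring $\mathcal O$ is finite over $\mathcal O^p$, so it has a basis $(b_i)$ over $\mathcal O^p$. Then the quantities $|\sum a_i^pb_i|$ and $\max|a_i|^p$ agree up to a bounded factor.

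We equip finite-dimensional $K$-vector spaces with maximum norms. By the above, the maximum norm for a $K$-basis is equivalent to the maximum norm for any $K^p$-basis. In particular, $K^p$-subspaces are closed and $K^p$-linear maps are bounded.

\begin{lemma}\label{growth}
Let $W\subseteq\Omega^{\oplus m}$ be a $K$-subspace such that $C(W\cap Z^{\oplus m})\subseteq W$. Suppose that a sequence $(\omega_n)$ converges to $\omega$ in $\Omega^{\oplus m}$, that $s_n\in K^p$ satisfy $|s_n|\to\infty$, and that $[s_n\omega_n]\in[W]$ for all $n$. Then $\omega\in W+Z^{\oplus m}$.
\end{lemma}
\begin{proof}
Put $X:=\Omega^{\oplus m}/W$, and let $Y\subseteq X$ be the image of $Z^{\oplus m}$, which is a $K^p$-subspace. By the assumption on $W$, the Cartier operator induces an additive map $C:Y\to X$ with $C(a^py)=aC(y)$. Expanding in a $K^p$-basis of $Y$, we find a constant $\kappa$ such that
$$\|Cy\|\leqslant\kappa\|y\|^{1/p}\qquad\text{for all }y\in Y.$$
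In particular, $\|y-Cy\|=\|y\|$ when $\|y\|$ is large enough.

By Fact \ref{am}, there are $y_n\in Y$ such that $s_n\omega_n=y_n-Cy_n$ in $X$. It follows that $\|y_n\|=O(|s_n|)$, and so $s_n^{-1}Cy_n\to 0$. Thus the image of $\omega$ in $X$ is the limit of the elements $s_n^{-1}y_n\in Y$. Since $Y$ is closed, this image belongs to $Y$.
\end{proof}

\begin{cor}\label{detect}
The following statements hold.
\begin{enumerate}
\item If $\omega\in\Omega$ and $[a^p\omega]=0$ for all $a\in A$, then $\omega\in B$.

\item If $x,y\in A$, $dy\neq 0$ and $[A\,dx]\subseteq[K\,dy]$, then $dx\in K\,dy$.

\item Let $q\in\{p,p^2\}$ and let $(\omega_x)_{x\in A}$ be a family in $\Omega$. Suppose that for each $a\in A$, there is $u\in K$ such that $[a^q\omega_x]=[u\,dx]$ for all $x\in A$. Then there is $v\in K$ such that $d\omega_x=dv\wedge dx$ for all $x\in A$.
\end{enumerate}
\end{cor}
\begin{proof}
In each item, we apply Lemma \ref{growth} to a constant sequence $(\omega_n)$ and to $s_n=t^{np^2}$.

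For Item (1), the lemma with $W=0$ gives $\omega\in Z$. Therefore $[aC\omega]=[a^p\omega]=0$ for all $a\in A$. So for each $b\in A$, the form $bC\omega$ satisfies the same assumption as $\omega$, and hence it is closed. Thus $db\wedge C\omega=0$ for all $b\in A$. By \eqref{wedge}, we get $C\omega=0$, that is $\omega\in B$.

For Item (2), suppose that $dx$ and $dy$ are linearly independent, and extend $x,y$ to a $p$-basis of $K$. If $f\,dy$ is closed, then $f=\sum_{i<p}f_i^py^i$ for some $f_i\in K$, and $C(f\,dy)=f_{p-1}\,dy$. So the lemma applies to $W=K\,dy$ and $\omega=x^{p-1}y\,dx$. It gives $f\in K$ such that $x^{p-1}y\,dx+f\,dy$ is closed. Looking at the coefficient of $dx\wedge dy$, we obtain $\partial f/\partial x=x^{p-1}$. This is impossible, since $(\partial/\partial x)^p=0$.

For Item (3), we fix $x_1,x_2\in A$ with linearly independent differentials. Let $x\in A$ and
$$W:=K\cdot(dx_1,dx_2,dx)\subseteq\Omega^{\oplus 3}.$$
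If $v\,dx_1$ and $v\,dx_2$ are closed, then $v\in K^p$ by \eqref{wedge}. Hence $C(W\cap Z^{\oplus 3})=0$, and the lemma applies to $(\omega_{x_1},\omega_{x_2},\omega_x)$. We obtain $v\in K$ such that
$$d\omega_{x_1}=dv\wedge dx_1,\qquad d\omega_{x_2}=dv\wedge dx_2,\qquad d\omega_x=dv\wedge dx.$$
By \eqref{wedge}, the first two equalities determine $dv$, so $dv$ does not depend on $x$.
\end{proof}

The next lemma is where the ring of constants appears.
\begin{lemma}\label{scalar}
We have the following.
\begin{enumerate}
\item The additive maps $\varphi:A/A^p\to A/A^p$ such that $d\varphi(x)\in K\,dx$ for all $x$ are exactly the multiplications by elements of $A^p$. They form a ring isomorphic to $A^p$.

\item A $K$-linear map $T:\Omega\to\Omega$ such that $T(B)\subseteq B$ is the multiplication by an element of $K^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For Item (1), we write $d\varphi(x)=c_x\,dx$ for non-zero $x\in A/A^p$. If $dx$ and $dy$ are linearly independent, then additivity gives $c_x=c_{x+y}=c_y$. If they are dependent, we compare both with a third element. So $c_x=c$ does not depend on $x$. All the forms $c\,dx$ are closed, so $c\in K^p$ by \eqref{wedge}. Multiplication by $c$ preserves the non-zero finite $A^p$-module $dA\subseteq\Omega$. Hence $c$ is integral over $A^p$, and $c\in A^p$ by normality. The converse is clear, and $A/A^p$ is a faithful $A^p$-module.

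For Item (2), by Item (1) applied to $K$ in place of $A$, it is enough to show that $T(dx)\in K\,dx$ for $x\in K\setminus K^p$. We write $T(dx)=df$. If $p>2$, then $x\,dx$ is exact, so $x\,df$ is exact and $dx\wedge df=0$.

If $p=2$, we extend $x$ to a $p$-basis, take any other element $y$ of this $p$-basis, and write $T(dy)=dg$. The form $y\,df+x\,dg=T(d(xy))$ is exact, so $f\,dy+g\,dx=dh$ for some $h\in K$. Then $\partial f/\partial y=\partial^2h/\partial y^2=0$. Since this holds for each such $y$, we get $df\in K\,dx$.
\end{proof}

\begin{definition}
Let $q\in\{p,p^2\}$. An additive map $\varphi:A/A^q\to A/A^q$ \emph{has an adjoint} if for each $\eta\in H^1(A,\alpha_q^\vee)$, there is $\eta'\in H^1(K,\alpha_q^\vee)$ such that
$$\varphi(x)\cup\eta=x\cup\eta'\quad\text{in }H^2(K,\mu_p)$$
for all $x\in A/A^q$.
\end{definition}

\begin{prop}\label{adjoint}
We have the following.
\begin{enumerate}
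\item If $\varphi:A/A^p\to A/A^p$ has an adjoint, then there is $g\in A$ such that $\varphi(x)=g^px$ for all $x$.

\item Suppose that $\varphi:A/A^{p^2}\to A/A^{p^2}$ has an adjoint, and that $g,h\in A$ satisfy
$$\varphi(x^p)=(g^px)^p,\qquad \varphi(x)\equiv h^px\pmod{A^p}$$
for all $x\in A$. Then $h=g^p$.
\end{enumerate}
\end{prop}
\begin{proof}
For Item (1), we fix $y\in A$ and put $\omega_x:=y\,d\varphi(x)$. For each $a\in A$, there is $u\in K$ such that for all $x\in A$:
$$[a^p\omega_x]=-[\varphi(x)\,d(a^py)]=-[x\,du]=[u\,dx].$$
By Corollary \ref{detect}(3), there is $v_y\in K$ such that
$$dy\wedge d\varphi(x)=dv_y\wedge dx\qquad\text{for all }x\in A.$$
If $\sum f_j\,dx_j=0$ with $f_j\in K$ and $x_j\in A$, then $dy\wedge\sum f_j\,d\varphi(x_j)=0$ for all $y\in A$, so $\sum f_j\,d\varphi(x_j)=0$ by \eqref{wedge}. Therefore $dx\mapsto d\varphi(x)$ extends to a $K$-linear map $T:\Omega\to\Omega$. Since $dA$ spans $B$ over $K^p$, we have $T(B)\subseteq B$. We conclude by Lemma \ref{scalar}(2), followed by Lemma \ref{scalar}(1).

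For Item (2), we put $\psi(x):=\varphi(x)-g^{p^2}x$ and $b:=h-g^p$. The map $\psi$ has an adjoint, it vanishes on $p$-th powers, and $\psi(x)\equiv b^px$ modulo $A^p$. We choose $y\in A\setminus A^p$ and put $\eta:=y^{p-1}dy$. For $a\in A$, we have
$$a^{p^2}\eta=(a^py)^{p-1}d(a^py).$$
This form is the pull-back of $Y^{p-1}dY\in H^1(\Ff_p[Y],\alpha_{p^2}^\vee)$ along $Y\mapsto a^py$, so it comes from $H^1(A,\alpha_{p^2}^\vee)$. Hence there is $\eta'\in\Omega$ such that
$$[a^{p^2}\psi(x)\eta]=[x\eta']\qquad\text{for all }x\in A,$$
where we have chosen a representative in $A$ of each $\psi(x)$. The left-hand side vanishes for $x\in A^p$, so $\eta'$ is exact by Corollary \ref{detect}(1). Writing $\eta'=-du$, we get $[x\eta']=[u\,dx]$.

Thus Corollary \ref{detect}(3) applies to $\omega_x:=\psi(x)\eta$. It gives $v\in K$ such that
$$b^p\,dx\wedge\eta=dv\wedge dx\qquad\text{for all }x\in A.$$
By \eqref{wedge}, we have $b^p\eta=-dv$. Applying $C$, we obtain $b\,dy=0$, so $b=0$.
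\end{proof}

\section{Rings of constants and reconstruction}\label{secconst}
Our goal in this section is Theorem \ref{main}. We first recover the ring of constants $A^p$, and with it the ring $A$. Then we show that a torsor isomorphism which is trivial on the constants is trivial.

\begin{definition}
Let $A$ be admissible. For $x\in A/A^p$, we put
$$I_x:=\{a\cup x\ |\ a\in A\}=[A\,dx]_A\subseteq S(A).$$
Non-zero elements $x,y\in A/A^p$ are \emph{linked} if there is a non-zero $z\in A/A^p$ such that $I_z\subseteq I_x\cap I_y$.
\end{definition}

\begin{lemma}\label{linked}
Let $A$ be admissible with field of fractions $K$, and let $x,y\in A/A^p$ be non-zero. If $dx$ and $dy$ are linearly dependent in $\Omega_K$, then $x$ and $y$ are linked. If $e(A)\geqslant 2$, then the converse holds as well.
\end{lemma}
\begin{proof}
Since $\Omega_K=\Omega_A\otimes_AK$, linear dependence gives $f,g\in A$ with $f\neq 0$ and $f\,dx=g\,dy$ in $\Omega_A$. The class $z:=f^px$ is non-zero, and $dz=f^p\,dx=f^{p-1}g\,dy$. So $I_z\subseteq I_x\cap I_y$.

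Conversely, suppose that $e(A)\geqslant 2$ and $I_z\subseteq I_x\cap I_y$ for a non-zero $z$. Restricting to $K$ and using Corollary \ref{detect}(2), we get $0\neq dz\in K\,dx\cap K\,dy$.
\end{proof}

\begin{theorem}\label{weak}
Let $A$ and $A'$ be admissible with $e(A)\geqslant 2$, and let $\Phi$ be a torsor isomorphism from $A$ to $A'$. Then there is a unique $\ka$-algebra isomorphism $\sigma:A\to A'$ such that
$$\Phi(a^px)=\sigma(a)^p\,\Phi(x)$$
for all $a\in A$ and $x\in A/A^p=H^1(A,\alpha_p)$.
\end{theorem}
\begin{proof}
By Proposition \ref{transfer}, the map $\Phi:A/A^p\to A'/(A')^p$ is an additive bijection and $\beta(I_x)=I_{\Phi(x)}$. So $x,y$ are linked if and only if $\Phi(x),\Phi(y)$ are linked. By Lemma \ref{linked}, there is an unlinked pair for $A$, hence also for $A'$, and therefore $e(A')\geqslant 2$. By the same lemma, $\Phi$ and $\Phi^{-1}$ preserve linear dependence of pairs of differentials.

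It follows from Lemma \ref{scalar}(1) that conjugation by $\Phi$ is a ring isomorphism $A^p\to (A')^p$. Taking $p$-th roots, we obtain the unique ring isomorphism $\sigma$ satisfying the formula. It is $\ka$-linear, because $\Phi$ commutes with the endomorphisms $\lambda\in\ka$ of $\alpha_p$, which act by $\lambda^p$.
\end{proof}

\begin{remark}
Theorem \ref{weak} already proves the conjecture of \cite{RTZ} in transcendence degree at least two. Its proof uses only the powers of $\alpha_p$ and their Heisenberg extensions by $\mu_p$. Hence $A$ is determined by the largest quotient of $\pi(A)$ which has height one and is nilpotent of class at most two. This is parallel to the role of the abelian-by-central Galois groups in \cite{BT} and \cite{Pop12}.
\end{remark}

For the next two lemmas, we return to the notation of Section \ref{secforms}. We assume that $\Phi$ is a torsor isomorphism from $A$ to $A$ which is \emph{$A^p$-linear on $A/A^p$}, and $\beta$ is the automorphism of $S(A)$ given by Proposition \ref{transfer}.

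\begin{lemma}\label{betascalar}
There is $c\in\Ff_p$ such that for each $\xi\in S(A)$, the classes $\beta(\xi)$ and $c\xi$ have the same image in $H^2(K,\mu_p)$.
\end{lemma}
\begin{proof}
We extend $\Phi$ to a $K^p$-linear automorphism of $K/K^p$. We claim that there is a $K^p$-linear map
$$\Psi:\Omega/B\ra\Omega/B,\qquad \Psi(x\,dy)=\Phi(x)\,d\Phi(y).$$
The pairing $(x,y)\mapsto x\,dy$ from $K/K^p\times K/K^p$ to $\Omega/B$ is $K^p$-bilinear, and its values generate $\Omega/B$. So we need to check that if $\sum x_i\,dy_i$ is exact, then $\sum\Phi(x_i)\,d\Phi(y_i)$ is exact. After multiplying by a non-zero $p$-th power, we may assume that $x_i,y_i\in A$ and that $\sum x_i\,dy_i=dz$ holds in $\Omega_A$ for some $z\in A$. By Lemma \ref{symbols}(1), we have $\sum a^px_i\cup y_i=0$ for all $a\in A$. Applying $\beta$, we get
$$\Big[a^p\sum\Phi(x_i)\,d\Phi(y_i)\Big]=0\qquad\text{for all }a\in A,$$
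and the claim follows from Corollary \ref{detect}(1).

By construction, for $\eta\in\Omega_A$, the image of $\beta([\eta]_A)$ in $H^2(K,\mu_p)$ is $[\Psi\eta]$. It remains to show that $\Psi$ is the multiplication by an element of $\Ff_p$.

Let $\gamma:\Omega\to Z/B$ be the inverse of the Cartier operator, so that $\gamma(x\,dy)=x^py^{p-1}dy$. Applying $\beta$ to the last identity of Lemma \ref{symbols}(1), we obtain
\begin{equation}\label{psi}
[\Psi\gamma\eta]=[\Psi\eta]\qquad\text{for all }\eta\in\Omega_A.
\end{equation}
Replacing $\eta$ with $t^{np}\eta$ gives
$$\Big[t^{np^2}\big(\Psi\gamma\eta-t^{n(p-p^2)}\Psi\eta\big)\Big]=0.$$
We fix representatives of $\Psi\gamma\eta$ and $\Psi\eta$ in $\Omega$ and apply Lemma \ref{growth} with $W=0$. It shows that $\Psi\gamma\eta\in Z/B$. The elements $\gamma\eta$ with $\eta\in\Omega_A$ span $Z/B$ over $K^p$, so $\Psi$ preserves $Z/B$. Therefore
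$$T:=\gamma^{-1}\Psi\gamma:\Omega\ra\Omega$$
is well-defined and $K$-linear.

Since $[\gamma\omega]=[\omega]$ for all $\omega\in\Omega$, formula \eqref{psi} says that $[T\eta-\Psi\eta]=0$ for $\eta\in\Omega_A$. Both maps are $K^p$-linear, so Corollary \ref{detect}(1) gives $T\eta=\Psi\eta$ in $\Omega/B$, first for $\eta\in\Omega_A$ and then for all $\eta\in\Omega$. In particular, $T(B)\subseteq B$. By Lemma \ref{scalar}(2), the map $T$ is the multiplication by some $c\in K^p$, and then so is $\Psi$. The equality $\Psi\gamma=\gamma T$ now reads $c=c^p$, that is $c\in\Ff_p$.
\end{proof}

\begin{lemma}\label{linear}
Let $G$ be infinitesimal, $P\in H^1(A,G)$ and $P':=\Phi(P)$. For each representation $V$ of $G$, we have the following.
\begin{enumerate}
\item The map $\Phi_{V[1]}$ is induced by a unique $A$-linear map $g_V:{}^PV\to{}^{P'}V$.

\item The map $g_{V^{(p)}}$ coincides with the Frobenius twist $(g_V)^{(p)}$.
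\end{enumerate}
\end{lemma}
\begin{proof}
Put $M:={}^PV$ and $M':={}^{P'}V$. For $A$-linear maps $i:A\to M$ and $\ell:M'\to A$, and for $n\in\{1,2\}$, we consider the additive map
$$\varphi_n:=\ell_*\circ\Phi_{V[n]}\circ i_*:A/A^{p^n}\ra A/A^{p^n}.$$
It has an adjoint. Indeed, given $\eta\in H^1(A,\alpha_{p^n}^\vee)$, let $\theta\in H^1(A,M[n]^\vee)$ be the preimage of $(\ell^\vee)_*\eta$ under $\Phi_{V[n]^\vee}$. By Proposition \ref{transfer}(2) and Lemma \ref{betascalar}, we have in $H^2(K,\mu_p)$:
$$\varphi_n(x)\cup\eta=\Phi(i_*x)\cup\Phi(\theta)=c\,(i_*x\cup\theta)=x\cup c\,(i^\vee)_*\theta.$$

By Proposition \ref{adjoint}(1) and Example \ref{ex}(1), the map $\varphi_1$ is induced by an $A$-linear map $A\to A$. The modules $M$ and $M'$ are finite projective, so their identity maps are finite sums of linear maps factoring through $A$. Hence $\Phi_{V[1]}$ is induced by a linear map $g_V:M\to M'$. This map is unique, since each scalar $\ell g_Vi$ is determined by the corresponding $\varphi_1$. This proves Item (1).

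For Item (2), we use the naturality of $\Phi$ for the $G$-equivariant exact sequence
$$0\ra V[1]\ra V[2]\ra V^{(p)}[1]\ra 0.$$
By Example \ref{ex}(1), it shows that $\varphi_2$ satisfies the assumptions of Proposition \ref{adjoint}(2) with
$$g=\ell\, g_V\,i,\qquad h=\ell^{(p)}g_{V^{(p)}}\,i^{(p)}.$$
Therefore $\ell^{(p)}g_{V^{(p)}}\,i^{(p)}=\ell^{(p)}(g_V)^{(p)}\,i^{(p)}$ for all $i$ and $\ell$. The maps $i^{(p)}$ and $\ell^{(p)}$ generate $M^{(p)}$ and the dual of $(M')^{(p)}$, respectively, so the result follows.
\end{proof}

\begin{theorem}\label{main}
Let $A$ and $A'$ be admissible $\ka$-algebras with $e(A)\geqslant 2$. Then the natural map
$$\Isom_\ka(A,A')\ra\Isom_\ka(\pi(A'),\pi(A))$$
is a bijection.
\end{theorem}
\begin{proof}
Let $\Phi$ be a torsor isomorphism from $A$ to $A'$, and let $\sigma$ be given by Theorem \ref{weak}. Any isomorphism inducing $\Phi$ satisfies the formula from that theorem, so it equals $\sigma$. This proves injectivity.

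To see that $\sigma$ induces $\Phi$, we compose $\Phi$ with the torsor isomorphism induced by $\sigma^{-1}$. We may then assume that $A=A'$ and that $\Phi$ is $A^p$-linear on $A/A^p$, and we have to show that $\Phi$ is the identity on each $H^1(A,G)$. Every infinitesimal group scheme embeds in a Frobenius kernel of a general linear group. By Remark \ref{yoneda}(2), we may assume that
$$G=\ker\big(\GL(V)\to\GL(V^{(q)})\big),\qquad q=p^n.$$

We first apply Lemma \ref{linear} to the trivial one-dimensional representation. It shows that $\Phi$ acts on $H^1(A,\alpha_p)$ through a scalar $g_0\in A$ with $g_0=g_0^p$. Since $\Phi$ is bijective, $g_0\in\Ff_p^\times$.

Now let $P\in H^1(A,G)$ and $P':=\Phi(P)$. The representation $V^{(q)}$ of $G$ is trivial, which gives identifications
$$({}^PV)^{(q)}=V^{(q)}\otimes_\ka A=({}^{P'}V)^{(q)}.$$
These are the trivializations which describe $P$ and $P'$ in Example \ref{ex}(2). By Proposition \ref{transfer}(1), we have $g_{V^{(q)}}=g_0\cdot\id$. By Lemma \ref{linear}(2), the map
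$$g:=g_0^{-1}g_V:{}^PV\ra{}^{P'}V$$
satisfies $g^{(q)}=\id$. So $g$ is an isomorphism compatible with the trivializations, and $P\cong P'$ by Example \ref{ex}(2).
\end{proof}

\section{Torsors under arbitrary finite group schemes}\label{secfull}
We now apply Theorem \ref{main} to Nori's fundamental group scheme \cite{No}. For a reduced connected $\ka$-scheme $X$ of finite type and $x\in X(\ka)$, this is the profinite group scheme $\pn(X,x)$ whose homomorphisms to a finite group scheme $G$ classify the $G$-torsors over $X$ with a rational point above $x$. For $X=\spec(A)$, its largest pro-infinitesimal quotient is $\pi(A)$ (see \cite[Section 2.1]{OTZ}). So Theorem \ref{weak} has the following immediate consequence.

\begin{cor}
Let $(X,x)$ and $(X',x')$ be pointed normal affine varieties over $\ka$ with $\dim X\geqslant 2$. If $\pn(X,x)\cong\pn(X',x')$, then $X\cong X'$.
\end{cor}

From now on, $\ka$ is algebraically closed. For an admissible ring $A$, let $\wt A$ be the union of the finite \'etale $A$-algebras inside a fixed separable closure of its field of fractions. Let $\Gamma$ be the automorphism group of $\spec(\wt A)$ over $\spec(A)$, that is, the \'etale fundamental group. For each open subgroup $U\leqslant\Gamma$, the ring $\wt A^U$ is admissible and $e(\wt A^U)=e(A)$.

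By Remark \ref{yoneda}(1), an isomorphism between infinitesimal torsors over any of these rings is unique if it exists. So the cocycle conditions in Galois descent hold automatically, and for infinitesimal $G$ we have:
\begin{equation}\label{descent}
H^1(\wt A^U,G)=H^1(\wt A,G)^U,\qquad H^1(\wt A,G)=\bigcup_UH^1(\wt A^U,G).
\end{equation}
The group $\Gamma$ acts on $\pi(\wt A)$. By \eqref{descent}, $\pi(\wt A)$ is the limit of finite quotients on which $\Gamma$ acts through finite groups. Hence
$$\pn(A):=\pi(\wt A)\rtimes\Gamma$$
is a profinite group scheme. This definition needs no rational point, so it applies to function fields too. The next lemma justifies the notation; compare \cite{EHS} for the case of proper varieties.

\begin{lemma}
If $X=\spec(A)$ is a normal affine variety and $x\in X(\ka)$, then $\pn(X,x)\cong\pn(A)$.
\end{lemma}
\begin{proof}
A finite group scheme over $\ka$ decomposes as $G=G^0\rtimes G(\ka)$. Let $P$ be a right $G$-torsor over $X$. After choosing a lift of $x$ to $\wt X:=\spec(\wt A)$, a rational point of $P$ above $x$ is the same as an $X$-morphism $s:\wt X\to P/G^0$. Such an $s$ defines a continuous homomorphism $\rho:\Gamma\to G(\ka)$ by $s\circ\tau=s\cdot\rho(\tau)^{-1}$. Pulling back $P\to P/G^0$ along $s$, we also get a $G^0$-torsor $P^0$ over $\wt X$. For each $\tau\in\Gamma$, the torsor $\tau^*P^0$ is isomorphic to the push-out of $P^0$ along conjugation by $\rho(\tau)$.

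Conversely, for a pair $(P^0,\rho)$ with this property, these isomorphisms are unique. So they define a descent datum on the $G$-torsor induced from $P^0$, and we recover $(P,s)$. Such pairs are exactly the homomorphisms $\pi(\wt A)\rtimes\Gamma\to G^0\rtimes G(\ka)$.
\end{proof}

\begin{theorem}\label{full}
Assume that $\ka$ is algebraically closed, and let $A$ and $A'$ be admissible with $e(A)\geqslant 2$. Then every isomorphism $\pn(A')\to\pn(A)$ is induced by a unique $\ka$-algebra isomorphism $\wt A\to\wt{A'}$ which maps $A$ onto $A'$. Consequently, we have a bijection
$$\Isom_\ka(A,A')\ra\Isom_\ka\big(\pn(A'),\pn(A)\big)/\Gamma,$$
where $\Gamma=\pn(A)(\ka)$ acts by conjugation.
\end{theorem}
\begin{proof}
An isomorphism $\phi:\pn(A')\to\pn(A)$ preserves the identity components and the reduced subgroup schemes. So it consists of an isomorphism of profinite groups $\rho:\Gamma'\to\Gamma$ and a $\rho$-equivariant torsor isomorphism $\Phi$ from $\wt A$ to $\wt{A'}$.

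Let $U\leqslant\Gamma$ be open and normal, and put $U':=\rho^{-1}(U)$. By \eqref{descent}, $\Phi$ restricts to a torsor isomorphism $\Phi_U$ from $\wt A^U$ to $(\wt{A'})^{U'}$. By Theorem \ref{main}, it is induced by a unique isomorphism
$$\sigma_U:\wt A^U\ra(\wt{A'})^{U'}.$$
Since $\Phi_U$ is $\rho$-equivariant, uniqueness implies that $\sigma_U$ is $\rho$-equivariant. If $U_1\leqslant U$ is another open normal subgroup of $\Gamma$, then $\sigma_{U_1}$ therefore restricts to an isomorphism $\wt A^U\to(\wt{A'})^{U'}$. By \eqref{descent}, this restriction induces $\Phi_U$, so it equals $\sigma_U$.

The union of the maps $\sigma_U$ is an isomorphism $\wt A\to\wt{A'}$ taking $A$ onto $A'$. It induces $\Phi$ and $\rho$, hence $\phi$. Any isomorphism inducing $\phi$ restricts to $\sigma_U$ for each $U$, so it is unique. The last statement follows, because the extensions to $\wt A$ of a given isomorphism $A\to A'$ form a single $\Gamma$-orbit.
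\end{proof}

\begin{remark}\label{curves}
We finish with comments on the assumptions.
\begin{enumerate}
\item Affineness cannot be dropped, since all projective spaces have trivial Nori fundamental group scheme (\cite{No}).

\item Our method does not reach transcendence degree one. There, any two differentials are linearly dependent, so Lemma \ref{linked} carries no information. For the function field $K$ of a curve over an algebraically closed field, we even have $H^2(K,\mu_p)=0$ by Tsen's theorem. The Galois-theoretic analogue of Theorem \ref{weak} is false for such fields, because their absolute Galois groups are free of the same rank (\cite{Har, Pop95}).
\end{enumerate}
\end{remark}

For global function fields, the absolute Galois group does determine the field (\cite{Uch}), and the symbols do not vanish. This singles out the following remaining case of the conjecture.
\begin{question}
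Let $\ka$ be finite and let $K$ be the function field of a curve over $\ka$. Does $\pi(K)$ determine $K$?
\end{question}

\end{document}
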